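\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\saw}[1]{(\!( #1 )\!)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem*{utheorem}{Theorem}
\newtheorem*{ucorollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{ntheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[The genus one state and Hertling's conjecture]{The genus one state of a singularity and Hertling's variance conjecture}
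\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hertling conjectured that the variance of the spectrum of an isolated hypersurface singularity is at most one twelfth of its width. We show that this is false in any number $n\ge 4$ of variables. We also prove, for every singularity, the weak form of the conjecture stated by Br\'elivet and Hertling: the variance is less than $n/12$. The bound we obtain is an equality for homogeneous singularities, and it implies Hertling's inequality up to a factor of three.

The proof of the bound uses Costello's idea that a Gromov-Witten type potential is a state, which becomes a function only when a polarisation is chosen. We compare the genus one part of this state in the polarisations given by stationary phase and by complex conjugation. The counterexamples are found by guessing the value of the genus one potential on a mirror surface of general type, and are then checked directly.
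\end{abstract}

\maketitle

\section{Notation}
The ground field is $\C$. The letter $f$ denotes a germ $(\C^n,0)\to(\C,0)$ with an isolated critical point, $J_f$ its Jacobian ideal and $\mu$ its Milnor number. By $\Hess$ we mean the determinant of the Hessian matrix.

For an endomorphism $A$ of a hermitian space, $A^\dagger$ is the adjoint and $\norm A^2=\tr AA^\dagger$. The fractional part of a real number $y$ is $\{y\}$, and $\saw y=\{y\}-\frac12$ for $y\notin\Z$. The letter $\gamma$ stands for various positive constants.

\section{Acknowledgements}
The point of view on polarisations in the proof of Theorem \ref{upper} is taken from Costello \cite{Co}. The link between the variance and genus one is Hertling's \cite{He1}. Other debts are listed in section \ref{earlier}.

\section{The spectrum of a singularity}

The spectrum of $f$, defined by Steenbrink \cite{St}, is a list of rational numbers
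$$0<\alpha_1\le\dots\le\alpha_\mu<n,\qquad \alpha_i+\alpha_{\mu+1-i}=n.$$
The numbers $e^{2\pi i\alpha_j}$ are the eigenvalues of the monodromy. Adding the square of a new variable to $f$ shifts the whole list by $\frac12$. Put
$$V(f)=\sum_i(\alpha_i-n/2)^2,\qquad \Var(f)=V(f)/\mu .$$

\begin{conjecture}[Hertling {\cite[Chapter 14]{He1}}]
$\Var(f)\le(\alpha_\mu-\alpha_1)/12$.
\end{conjecture}

\begin{conjecture}[Weak form, Br\'elivet-Hertling \cite{BH}]
$\Var(f)<n/12$.
\end{conjecture}

The number $n/12$ is the variance of the limit distribution proposed for the spectrum by K. Saito \cite{KSa}. The main known cases are these.

\begin{utheorem}[Hertling \cite{He1}, Dimca \cite{Di}, M. Saito \cite{MSa2}, Br\'elivet \cite{Br}]
Hertling's inequality is an equality if $f$ is weighted homogeneous. The inequality holds for all $f$ when $n=2$.
\end{utheorem}

As far as I know, both conjectures have been open for every $n\ge3$.

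\section{Informal outline of the argument}

\subsection{One state, several potentials}
In \cite{Co}, a Calabi-Yau category determines a line in the Fock module of a symplectic space $\mc H$ with a Lagrangian subspace $\mc H_+$. No semisimplicity is needed for this. To read off a potential one must choose a complement to $\mc H_+$, and two choices differ by the quantisation of a loop $\phi=1+u\phi_1+\cdots$.

We need one coefficient of this picture, that of genus one with one marked point. The quantised loop changes it by joining two legs of the genus zero three point function. So the change is a multiple of the trace of $\phi_1$ composed with a multiplication operator. We call a system of one-forms obeying this rule a \emph{genus one state}.

For a family of polynomials, $\mc H_+$ is the Brieskorn module. We construct its genus one state by hand in section \ref{state}. We neither prove nor use that it agrees with the one defined by matrix factorisations.

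\subsection{The upper bound}
Let $\theta$ be the least exponent such that $|\nabla f(x)|\ge\gamma|x|^\theta$ near $0$. Let $\lct(J_f)>0$ be the supremum of the $c$ for which $|\nabla f|^{-2c}$ is integrable near $0$.

\begin{ntheorem}\label{upper}
For every isolated hypersurface singularity,
$$\Var(f)\ \le\ \frac{\theta}{\theta+1}\cdot\frac{n-\lct(J_f)}{12}\ <\ \frac n{12}.$$
\end{ntheorem}

If $f$ is homogeneous of degree $m$, then $\theta=m-1$ and $\lct(J_f)=n/(m-1)$, and the first inequality is an equality.

\begin{ucorollary}
If $f$ has multiplicity $m\ge3$, then
$$\Var(f)<\frac m{m-2}\cdot\frac{\alpha_\mu-\alpha_1}{12}.$$
For every $f$ we have $\Var(f)\le(\alpha_\mu-\alpha_1)/4$.
\end{ucorollary}
\begin{proof}
One has $\alpha_1\le n/m$ \cite[Theorem E]{MP}, so $\alpha_\mu-\alpha_1\ge n(m-2)/m$. For the last assertion, split off the squares from $f$. This changes neither side.
\end{proof}

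Here is the idea of the proof. Near a Morse function, stationary phase provides a polarisation. In it the state is the logarithmic derivative of the product of the Hessians. Complex conjugation provides a second polarisation, which is defined everywhere, and in which the state is the derivative of a smooth real function. Suitably normalised, the second potential is larger than the first.

Now multiply $f$ by a large number $r$. The second potential decreases like $-V(f)\log r$. It hardly changes when $f$ is perturbed to a Morse function by a linear term of size $r^{-\theta/(\theta+1)}$. So the Hessians of the perturbation must be small, and a volume estimate limits how small they can be.

\subsection{The counterexamples}
Hertling showed that the genus one potential $G$ of the unfolding of $f$ satisfies
$$48\,E(G)=\mu(\alpha_\mu-\alpha_1)-12V(f),$$
where $E$ is the Euler field. If the state depends only on a category, one should be able to compute $E(G)$ on a mirror orbifold $X$. When $X$ is a surface with isolated quotient singularities, the expected answer is $-K_X^2/24$. This has the wrong sign for the conjecture if $K_X$ is ample.

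Koll\'ar \cite{Ko} found rational surfaces of this kind, namely $\sum y_i^{a_i}y_{i-1}=0$ in $\mathbb P(w_1,\dots,w_4)$. Transposing the exponents and adding the product of the variables suggests a mirror singularity. This reasoning is only a guide, and the proof of the next theorem does not depend on it.

\begin{ntheorem}\label{counter}
Let $a_1,\dots,a_4\ge2$ be integers, with indices read modulo $4$. Put
$$D=a_1a_2a_3a_4-1,\qquad w_i=a_{i+1}a_{i+2}(a_{i+3}-1)+a_{i+1}-1,\qquad \kappa=D-\sum w_i .$$
Suppose that the $w_i$ are pairwise coprime and that $\kappa>0$. Then
$$f=x_1^{a_1}x_2+x_2^{a_2}x_3+x_3^{a_3}x_4+x_4^{a_4}x_1+x_1x_2x_3x_4$$
has an isolated critical point at $0$, with $\mu=1+\sum w_i$, $\alpha_1=1$, $\alpha_\mu=3$, and
$$\Var(f)=\frac{\alpha_\mu-\alpha_1}{12}+\frac1{6\mu}\cdot\frac{D\kappa^2}{w_1w_2w_3w_4}.$$
\end{ntheorem}

For example, $a=(3,3,4,4)$ gives $w=(38,35,27,29)$, $D=143$ and $\kappa=14$. Then $\mu=130$ and
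$$\Var(f)=\frac16+\frac{77}{2231550}.$$
For $a=(3,3,4,t)$ we have $w=(12t-10,\,8t+3,\,7t-1,\,29)$ and $\kappa=9t-22$. Coprimality is a periodic condition on $t$, so there are infinitely many examples. Adding squares gives counterexamples for every $n\ge4$.

I have not decided Hertling's inequality for $n=3$. Nor do I treat the higher moments considered in \cite{BH}.

\subsection{Relations with earlier work}\label{earlier}
The genus one potential of a semisimple Frobenius manifold was computed by Dubrovin and Zhang \cite{DZ} and by Givental \cite{Gi}. For singularities, Hertling \cite[Chapter 14]{He1} proved that it extends over the caustic, and deduced the weighted homogeneous case of his conjecture. Theorem \ref{regular} below is his extension theorem, restated for an arbitrary polarisation, and it too is proved by reduction to $A_2$.

The function $\psi$ of section \ref{bound} is essentially the logarithm of the tau function of Cecotti and Vafa \cite{CV}. Equation \eqref{anomaly} is the genus one holomorphic anomaly equation \cite{BCOV}; for its categorical form see \cite{ST}. Relations between the spectrum and analytic torsion are studied in \cite{EF}. The analytic results we rely on are due to Sabbah, Hertling, Simpson and Mochizuki, and are stated in section \ref{hermitian}.

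The formula in Theorem \ref{counter} has the shape of the Libgober-Wood identity, in Batyrev's version for singular varieties \cite{Ba}.

\section{Brieskorn modules and their polarisations}

Fix $N\ge4$. Let $\mc S$ be the space of polynomials $F$ of degree $N$ on $\C^n$ whose part of degree $N$ has an isolated critical point. Each has $\rho=(N-1)^n$ critical points, counted with multiplicity. Using polynomial forms, put
$$K=\Omega^n/dF\wedge\Omega^{n-1},\qquad \mc H_+=\Omega^n[[u]]/(u\,d-dF\wedge)\,\Omega^{n-1}[[u]].$$
The Koszul complex of $dF$ is exact except in top degree. So $K$ is a holomorphic vector bundle of rank $\rho$ on $\mc S$, and $\mc H_+$ is a bundle of free $\C[[u]]$ modules with $\mc H_+/u\mc H_+=K$.

We get the same modules from holomorphic forms defined near the critical set, since this is true modulo $u$. In particular $\mc H_+$ is locally a direct sum, over small neighbourhoods of the critical points, and each summand may be computed in any coordinates.

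Think of a form $\xi$ as the integrand $e^{-F/u}\xi$. Differentiation then defines the Gauss-Manin connection $\nabla$ on $\mc H=\mc H_+[u^{-1}]$, in the directions of $\mc S$ and of $u$. Its leading terms are the following commuting endomorphisms of $K$:
$$C_X=\text{multiplication by }-X(F),\qquad \mc U=\text{multiplication by }F.$$
Here $X$ is a tangent vector of type $(1,0)$ to $\mc S$.

\begin{definition}
A polarisation over an open subset of $\mc S$ is an isomorphism $\sigma:K[[u]]\to\mc H_+$ of $\C[[u]]$ modules, depending smoothly on $F$, which is the identity modulo $u$.
\end{definition}

The corresponding complement to $\mc H_+$ is $\bigoplus_{k>0}u^{-k}\sigma(K)$. We shall not need it to be Lagrangian. Any two polarisations are related by $\sigma'=\sigma\phi$, where $\phi=1+u\phi_1+\cdots$.

Let $H(F)$ be the determinant of multiplication by $\Hess F$ on $K$. This is a holomorphic function on $\mc S$. The set $\mc S^\circ$ where it is non-zero consists of the Morse functions. There $H=\prod\Hess F(p_i)$, where $p_1,\dots,p_\rho$ are the critical points. Put $c_i=F(p_i)$.

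Over $\mc S^\circ$, the stationary phase expansions at the $p_i$ of
$$(2\pi u)^{-n/2}e^{c_i/u}\int e^{-F/u}\xi$$
identify $\mc H_+$ with $\C[[u]]^\rho$, up to signs and order. This gives a holomorphic polarisation $\sigma_0$ and a local frame of $K$, which we use for all matrix entries. In this frame
\begin{equation}\label{diag}
\mc U=\operatorname{diag}(c_i),\qquad C=-\operatorname{diag}(dc_i),\qquad
\sigma_0^{-1}\nabla\sigma_0=d+\frac Cu+\Big(\frac{\mc U}u+\frac n2\Big)\frac{du}u .
\end{equation}

\section{The genus one state}\label{state}

\begin{theorem}\label{regular}
To each polarisation $\sigma$ over an open subset of $\mc S$ one can attach a smooth $(1,0)$-form $\omega_\sigma$, compatibly with restriction, in such a way that
$$\omega_{\sigma\phi}=\omega_\sigma+\tr(\phi_1C),\qquad \omega_{\sigma_0}=\tfrac1{24}\,d\log H.$$
\end{theorem}

\begin{proof}
Over $\mc S^\circ$ write $\sigma=\sigma_0R$, with $R=1+uR_1+\cdots$. We have no choice but to put
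\begin{equation}\label{omega}
\omega_\sigma=\tr(R_1C)+\tfrac1{24}\,d\log H ,
\end{equation}
and this obeys the transformation rule. We must show that it extends smoothly across $H=0$. By the rule, it is enough to check this for one holomorphic polarisation near each point.

Since $N\ge4$, the $3$-jet of $F$ at any point can be prescribed. So the polynomials with a critical point worse than $A_2$ form a subset of codimension at least two. By Hartogs' theorem we may work near a polynomial whose critical points all have type $A_1$ or $A_2$.

Choose a polarisation which is a direct sum over these points. Then \eqref{omega} is a sum of local terms. A change of coordinates multiplies each local factor of $H$ by a unit. The terms from $A_1$ points are holomorphic. Near an $A_2$ point there are coordinates, depending on the parameters, in which
$$F=c+\tfrac13x_1^3-tx_1+\tfrac12(x_2^2+\dots+x_n^2),$$
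with $c$ and $t$ holomorphic functions on the base. Use the polarisation spanned by $dx$ and $x_1dx$.

The critical points are at $x_1=p$, where $p^2=t$. With $y=x_1-p$, the phase is a constant plus $py^2+y^3/3$, plus the squares. For the Gaussian with $\langle y^2\rangle=u/2p$ we have
$$\langle e^{-y^3/3u}\rangle=1+\frac{5u}{48p^3}+O(u^2),\qquad
\langle y\,e^{-y^3/3u}\rangle=-\frac u{4p^2}+O(u^2).$$
The linear function of $x_1$ equal to $1$ at $p$ and $0$ at $-p$ is $1+y/2p$. So the diagonal entry of $R_1$ at $p$ is
$$\frac5{48p^3}-\frac1{8p^3}=-\frac1{48p^3}.$$
The corresponding entry of $C$ is $p\,dt-dc$. Summing over $\pm p$ gives $\tr(R_1C)=-dt/24t$. The local factor of $H$ is $-4t$, so the two poles in \eqref{omega} cancel.
\end{proof}

\section{The hermitian polarisation}\label{hermitian}

\subsection{Results we use}
The polynomials in $\mc S$ are tame, and form a family which is topologically trivial at infinity. Lefschetz thimbles give the Gauss-Manin system a real structure. Sabbah \cite{Sab1} proved that the resulting TERP structure is pure and polarised. By Hertling \cite[Theorem 2.19]{He2}, this has the following consequence.

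\begin{theorem}\label{tt}
There are a polarisation $\sigma$ over the whole of $\mc S$, a hermitian metric on $K$ with Chern connection $\nabla^h$, and a smooth self-adjoint endomorphism $Q$ of $K$, such that
$$\sigma^{-1}\nabla\sigma=\nabla^h+\frac Cu+uC^\dagger+\Big(\frac{\mc U}u-Q+\frac n2-u\,\mc U^\dagger\Big)\frac{du}u .$$
In particular $K$ is a harmonic bundle with Higgs field $C$.
\end{theorem}

\begin{theorem}[Sabbah {\cite[Theorem 7.1]{Sab2}}; see also \cite{Mo1}]\label{limit}
Let $F\in\mc S$. As $r\to+\infty$, the eigenvalues of $Q$ at $rF$ converge to the numbers $\alpha-n/2$, where $\alpha$ runs through the spectra of all the critical points of $F$.
\end{theorem}

The last input is Mochizuki's form of Simpson's main estimate.

\begin{theorem}[{\cite[Section 2]{Mo2}}]\label{orth}
Consider a harmonic bundle of rank $\rho$ on the disc $|s|<3$, with Higgs field $A\,ds$. Let $d\ge1$, and let $T\subset\C$ be a finite set whose points have mutual distances at least $d$ and modulus at most $Md$. Suppose that every eigenvalue of $A$ lies within $d/100$ of $T$. Then the spectral projections $\pi_a$, for $a\in T$, satisfy
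$$\|\pi_a-\pi_a^\dagger\|\le\gamma^{-1}e^{-\gamma d}\qquad\text{on }|s|\le2,$$
where $\gamma$ depends only on $\rho$ and $M$.
\end{theorem}

\subsection{The state in this polarisation}
From now on $\sigma$ is the polarisation of Theorem \ref{tt}, and $\omega=\omega_\sigma$. Over $\mc S^\circ$ write $\sigma=\sigma_0R$. The matrix $R$ intertwines the connection of Theorem \ref{tt} with that of \eqref{diag}. Comparing coefficients of $u^0$ and $u^1$ in the three directions gives
\begin{gather}
\bar X R_1=C_X^\dagger,\qquad XR_1=R_1[C_X,R_1]+[R_2,C_X],\label{Rbase}\\
Q=[R_1,\mc U],\qquad R_1=[R_2,\mc U]-R_1Q-\mc U^\dagger.\label{Ru}
\end{gather}

\begin{lemma}\label{closed}
The form $\omega+\bar\omega$ is closed. For holomorphic vector fields $X,Y$,
\begin{equation}\label{anomaly}
\bar Y\,\omega(X)=\tr(C_XC_Y^\dagger).
\end{equation}
\end{lemma}
\begin{proof}
By continuity we may work on $\mc S^\circ$. The first equation in \eqref{Rbase} gives \eqref{anomaly}. The right side of \eqref{anomaly} is a hermitian form, so $\bar\partial\omega+\partial\bar\omega=0$. The second equation in \eqref{Rbase} gives
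$$\tr(C_Y\,XR_1)=\tr(C_YR_1C_XR_1)-\tr(C_XC_YR_1^2).$$
This is symmetric in $X$ and $Y$, and $dC=0$ in our frame. So $\partial\omega=0$.
\end{proof}

\begin{lemma}\label{beta}
Where the critical values are distinct,
$$\tr(R_1C)-\sum_i\bar c_i\,dc_i=\sum_{i\ne j}\frac{Q_{ij}Q_{ji}}{c_j-c_i}\,dc_i+\sum_i\big((\mc U^\dagger)_{ii}-\bar c_i\big)\,dc_i .$$
\end{lemma}
\begin{proof}
By \eqref{Ru} we have $Q_{ij}=(R_1)_{ij}(c_j-c_i)$ and $-(R_1)_{ii}=(R_1Q)_{ii}+(\mc U^\dagger)_{ii}$. Multiply the second equation by $dc_i$ and sum.
\end{proof}

\section{The upper bound for the variance}\label{bound}

\subsection{A two parameter family}
Choose $k$ so that $f$ is $k$-determined, and let $N>k+2$. Let $F_0$ be the $k$-jet of $f$ plus a general polynomial with terms of degrees $k+1,\dots,N$. Then $F_0\in\mc S$, and its germ at $0$ is equivalent to $f$. Its other critical points are non-degenerate by Sard's theorem, since the added terms move the gradient freely at every $x\ne0$. We may assume that $f=F_0$.

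Let $B$ be the order of vanishing at $\ell=0$ of $H(F_0+\ell)$, as a function of the linear form $\ell$. Fix a general $\ell$. Then:
\begin{enumerate}
\item $H(F_0+\eps\ell)$ vanishes to order exactly $B$ at $\eps=0$.
\item $\ell$ takes distinct values at distinct critical points of $F_0$.
\item The set $\Lambda$ of those $\eps\in\C$ for which $F_0+\eps\ell$ is Morse with distinct critical values has finite complement.
\end{enumerate}
For (3), note that the derivative of $c_i$ with respect to the linear term is the point $p_i$, and these points are distinct.

Pull everything back to the family
$$e^z(F_0+\eps\ell),\qquad (z,\eps)\in\C^2,$$
and write $\tau=\operatorname{Re}z$ and $r=e^\tau$. By Lemma \ref{closed} there is a smooth real function $\Phi$ on $\C^2$ with $\partial\Phi=\omega$. Put
$$\Psi=\Phi-\sum_i|c_i|^2-\frac{n\rho}{12}\tau,\qquad \eta=\norm{\mc U}^2-\sum_i|c_i|^2 ,$$
counting critical values with multiplicity. The $c_i$ are the eigenvalues of $\mc U$, so $\eta\ge0$. For $\eps\in\Lambda$ put
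$$\psi=\Psi-\tfrac1{12}\log|H(F_0+\eps\ell)| .$$
Since $H(e^zF)=e^{n\rho z}H(F)$, equation \eqref{omega} shows that $\partial\psi$ is the form in Lemma \ref{beta}.

We have $\partial_zc_i=c_i$, so that lemma gives $\partial_z\psi=\eta-\frac12\tr Q^2$. This is real. Hence $\Psi$ depends on $z$ only through $\tau$, and we write it as $\Psi(\tau,\eps)$. Also \eqref{anomaly} gives $\partial_z\partial_{\bar z}\Psi=\eta$. Therefore
\begin{equation}\label{ode}
\partial_\tau\Psi=2\eta-\tr Q^2,\qquad \partial_\tau^2\Psi=4\eta .
\end{equation}
The sum $\sum|c_i|^2$ is $e^{2\tau}$ times a continuous function of $\eps$. So $\Psi$ and its $\tau$-derivatives are continuous on $\C^2$, and \eqref{ode} holds for all $\eps$.

\subsection{Comparison of the two potentials}

\begin{lemma}\label{positive}
We have $\partial_\tau\Psi\le0$ everywhere. After adding a constant to $\Phi$, we have $\psi\ge0$ for all $\eps\in\Lambda$.
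\end{lemma}
\begin{proof}
Let $\eps$ range over a compact subset of $\Lambda$, and let $r\to\infty$. Apply Theorem \ref{orth} to a disc of small fixed radius in the $z$ direction, on which the Higgs field is $-\mc U\,dz$. It shows that the spectral projections of $\mc U$ satisfy $\|\pi_i-\pi_i^\dagger\|=O(e^{-\gamma r})$. In particular they are bounded. Since $(\mc U^\dagger)_{ii}=\sum_j\bar c_j\tr(\pi_i\pi_j^\dagger)$, we get
$$(\mc U^\dagger)_{ii}-\bar c_i=O(e^{-\gamma r}),\qquad \eta=O(e^{-\gamma r}).$$

By Theorem \ref{limit}, $\tr Q^2\to0$ for each such $\eps$. So $\partial_\tau\psi\to0$ by \eqref{ode}, and hence
$$\partial_\tau\psi=-4\int_\tau^\infty\eta .$$
This is non-positive, which proves the first assertion by continuity. It is also $O(e^{-\gamma r})$. Thus $\psi$ decreases to a finite limit $\psi_\infty(\eps)$, and $\tr Q^2=O(e^{-\gamma r})$ uniformly.

Now $Q$ is self-adjoint, so $Q_{ij}Q_{ji}=\tr(\pi_iQ\pi_jQ)=O(\tr Q^2)$. Lemma \ref{beta} shows that $\partial_\eps\psi\to0$ uniformly. As $\Lambda$ is connected, $\psi_\infty$ is constant. Subtract this constant from $\Phi$.
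\end{proof}

\begin{lemma}\label{slope}
$\Psi(\tau,0)=-V(f)\,\tau+o(\tau)$ as $\tau\to\infty$.
\end{lemma}
\begin{proof}
Let $y(\tau)=\partial_\tau\Psi(\tau,0)$. It is non-decreasing by \eqref{ode} and non-positive by Lemma \ref{positive}, so it has a finite limit $y_\infty$. A non-degenerate critical point has spectrum $\{n/2\}$, so Theorem \ref{limit} gives $\tr Q^2\to V(f)$. By \eqref{ode},
$$y'=2(y+\tr Q^2)\longrightarrow 2(y_\infty+V(f)).$$
Since $y$ converges, this limit is zero.
\end{proof}

\begin{lemma}\label{disc}
Let $\delta=r^{-\theta/(\theta+1)}$. As $\tau\to\infty$, the mean of $\Psi(\tau,\eps)$ over the circle $|\eps|=\delta$ is at most $\Psi(\tau,0)+O(1)$.
\end{lemma}
\begin{proof}
Restrict to the family $r(F_0+\delta s\ell)$, with $|s|<3$. The Higgs field is $A\,ds$, where $A$ is multiplication by $-r\delta\ell$.

The $\mu$ critical points near the origin satisfy $|p|=O(\delta^{1/\theta})$, by the definition of $\theta$. Since $r\delta^{1+1/\theta}=1$, the corresponding eigenvalues of $A$ are $O(1)$. Index the other critical points by $j$. Their eigenvalues are
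$$\lambda_j=-\partial_sc_j=-r\delta\big(\ell(p_j^0)+O(\delta)\big),$$
where the $p_j^0$ are the non-zero critical points of $F_0$. By condition (2), Theorem \ref{orth} applies with $d$ comparable to $r\delta$, which tends to infinity. So the rank one projections $\pi_j$ satisfy $\|\pi_j-\pi_j^\dagger\|=O(e^{-\gamma r\delta})$ on $|s|\le2$.

Let $A_0=A-\sum\lambda_j\pi_j$ and $g=\norm{A_0}^2$. The endomorphism $A_0$ is holomorphic, commutes with $A$, and has bounded eigenvalues. We claim that $g=O(1)$ on $|s|\le1$. We have
\begin{gather*}
\partial_s\partial_{\bar s}\log g\ge\|[A^\dagger,A_0]\|^2/g,\qquad
\|[A_0^\dagger,A_0]\|\ge\gamma\,(g-O(1)),\\
[A^\dagger,A_0]-[A_0^\dagger,A_0]=\sum\bar\lambda_j\,[\pi_j^\dagger-\pi_j,A_0]=o(1)\sqrt g .
\end{gather*}
The first inequality is the Bochner inequality for harmonic bundles \cite{Si}. The second is Henrici's bound on the departure from normality \cite{Hen}. Together they give constants $g_0$ and $\gamma$, independent of $r$, such that $\partial_s\partial_{\bar s}\log g\ge\gamma g$ wherever $g\ge g_0$.

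Consider a maximum of $g\cdot(4-|s|^2)^2$ on $|s|\le2$. At that point either $g<g_0$, or $\gamma g\le8/(4-|s|^2)^2$. This proves the claim.

We have $A_0\pi_j=\pi_jA_0=0$, and the $\pi_j$ are self-adjoint up to exponentially small errors. So by \eqref{anomaly}, on $|s|\le1$,
$$\partial_s\partial_{\bar s}\Big(\Phi-\sum_j|c_j|^2\Big)=\norm A^2-\sum_j|\lambda_j|^2=g+o(1)=O(1).$$
Thus the mean of $\Phi-\sum_j|c_j|^2$ over $|s|=1$ exceeds its value at $s=0$ by $O(1)$. The remaining $\mu$ terms $-|c_i|^2$ in $\Psi$ are non-positive, and vanish at $s=0$.
\end{proof}

\subsection{The size of the Hessians}

\begin{lemma}\label{volume}
$B\le\mu\,(n-\lct(J_f))$.
\end{lemma}
\begin{proof}
Near the origin, $\nabla f$ is a finite map of degree $\mu$. Let
$$h(\xi)=\prod_{\nabla f(p)=\xi}\Hess f(p),$$
the product being over the points near $0$. The other factors of $H$ are units, so $|h(\xi)|=O(|\xi|^B)$. By the inequality of arithmetic and geometric means,
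$$\int|\nabla f|^{-2c}\,dx=\int|\xi|^{-2c}\sum_{\nabla f(p)=\xi}|\Hess f(p)|^{-2}\,d\xi
\ \ge\ \gamma\int|\xi|^{-2c-2B/\mu}\,d\xi .$$
Here $\xi$ runs over a small ball, $x$ over its preimage near $0$, and the measures are Lebesgue measures. If $c<\lct(J_f)$ the left side is finite, so $c+B/\mu<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
For large $\tau$ the circle $|\eps|=\delta$ lies in $\Lambda$. On it, Lemma \ref{positive} and condition (1) give
$$\Psi(\tau,\eps)\ge\frac1{12}\log|H(F_0+\eps\ell)|=-\frac B{12}\cdot\frac\theta{\theta+1}\,\tau+O(1).$$
By Lemmas \ref{slope} and \ref{disc}, the mean of the left side is at most $-V(f)\tau+o(\tau)$. Therefore
$$12\,V(f)\le\frac\theta{\theta+1}\,B .$$
Now apply Lemma \ref{volume}.
\end{proof}

\section{The spectra of the examples}

\subsection{Box points}
Write $\Omega_h=\Omega^n/dh\wedge\Omega^{n-1}$ for a germ $h$, and $dx/x$ for $dx_1\cdots dx_n/x_1\cdots x_n$.

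Let $g$ be a germ which is convenient and non-degenerate for its Newton polyhedron. Let $\nu$ be the homogeneous function on the positive orthant which equals $1$ on the Newton boundary. It is a minimum of linear forms with positive coefficients. Give $x^m$ and $x^m\,dx/x$ the order $\nu(m)$. We use two facts.
\begin{enumerate}
\item[(N1)] The multiplicity of $\alpha$ in the spectrum of $g$ is $\dim\Gr^\alpha\Omega_g$ \cite{MSa1}.
\item[(N2)] $\Gr\big(\mc O/(x_i\partial_ig)\big)$ is the quotient of $\Gr\mc O$ by the classes of the $x_i\partial_ig$ in order one \cite{Kou}.
\end{enumerate}

Now let $h$ be a polynomial with an isolated critical point at $0$, whose exponent vectors are affinely independent. By a \emph{facet} of $h$ we mean a linear form $\ell$ with positive coefficients, which is at least $1$ on all the exponent vectors and equals $1$ on exactly $n$ of them, say $v_1,\dots,v_n$. Its \emph{box points} are the lattice points $\sum t_jv_j$ with all $0<t_j<1$.

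\begin{lemma}\label{box}
Let $m$ run over the box points of all the facets $\ell$ of $h$. The forms $x^m\,dx/x$ are linearly independent in $\Omega_h$, and the spectrum of $h$ contains the numbers $\ell(m)$, counted with multiplicity.
\end{lemma}
\begin{proof}
Let $g=h+\sum b_ix_i^{M}$, with $M$ large. It is equivalent to $h$ and has the same Jacobian ideal. Rescaling the variables and the function changes the coefficients of $h$ arbitrarily, by affine independence. So $g$ is non-degenerate for general $b_i$.

Each facet $\ell$ of $h$ cuts out a face of the Newton boundary of $g$, and $\nu=\ell$ on the cone over that face. The semigroup ring of this cone is a quotient of $\Gr\mc O$. In it the classes of the $x_i\partial_ig$ have the same span as $x^{v_1},\dots,x^{v_n}$. So the monomials of the box points of $\ell$ are independent modulo these classes. Those of the other facets map to zero.

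By (N2), all the box monomials are therefore independent in $\Gr(\mc O/(x_i\partial_ig))$. The map $\Omega_g\to\mc O/(x_i\partial_ig)$ sending $\varphi\,dx/x$ to $\varphi$ preserves filtrations. So the forms are independent in $\Gr\Omega_g$, and (N1) applies.
\end{proof}

\subsection{The Milnor number and the facets}
We now take the notation and hypotheses of Theorem \ref{counter}. Let
$$v_i=a_ie_i+e_{i+1},\qquad v_0=(1,1,1,1),\qquad W=\sum_{i=1}^4x^{v_i},$$
so that $f=W+x^{v_0}$. One checks that $\det(v_1,\dots,v_4)=D$ and that
\begin{equation}\label{circuit}
a_iw_i+w_{i-1}=D,\qquad\text{that is,}\qquad \sum_{i=1}^4w_iv_i=Dv_0 .
\end{equation}
In particular $D$ is coprime to each $w_i$.

Let $q$ be the linear form equal to $1$ on $v_1,\dots,v_4$. Its coefficients $q_i$ are positive, being given by the formula for $w_i/D$ with the cyclic order reversed. By \eqref{circuit}, $q(v_0)=1-\kappa/D<1$. So $v_0,\dots,v_4$ are affinely independent.

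\begin{lemma}\label{milnor}
Both $W$ and $f$ have isolated critical points at $0$. Their Milnor numbers are $D+1$ and $D+1-\kappa=1+\sum w_i$.
\end{lemma}
\begin{proof}
At a critical point of $f$ we have $x^{v_j}=-(w_j/D)\,x^{v_0}$ for all $j$, by \eqref{circuit}. In the torus this system has $\det(v_j-v_0)=D(1-q(v_0))=\kappa$ solutions, all simple.

Outside the torus it forces all $x^{v_j}=0$. Then no two adjacent coordinates are non-zero, so the gradient of $x^{v_0}$ vanishes. If $x_i\ne0$, then $\partial_{i+1}f=x_i^{a_i}\ne0$. So the origin is the only critical point outside the torus. The same argument shows that it is the only critical point of $W$.

The Milnor number of $W$ is $\prod(1-q_{i+1})/q_i=\prod a_i=D+1$. Since $W$ is the leading part of $f$ for the weights $q$, this is also the total number of critical points of $f$, with multiplicity.
\end{proof}

\begin{lemma}\label{facets}
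For $i=1,\dots,4$, the linear form $\ell_i$ equal to $1$ on $v_0$ and on the $v_j$ with $j\ne i$ is a facet of $f$.
\end{lemma}
\begin{proof}
Take $i=4$. By \eqref{circuit}, $\ell_4(v_4)=1+\kappa/w_4>1$. The forms equal to $1$ on $v_1,v_2,v_3$ make up an affine line. It contains $q$, and also the form $q'$ with coefficients
$$\big((1-1/a_2)/a_1,\ 1/a_2,\ 0,\ 1\big).$$
As $q(v_0)<1<q'(v_0)$, the form $\ell_4$ lies strictly between $q$ and $q'$. So its coefficients are positive.
\end{proof}

\subsection{The two spectra}

\begin{proposition}\label{spectra}
The spectrum of $f$ consists of $1,2,2,2,3$ and the numbers
$$1+\Big\{\frac{kw_{i+1}}{w_i}\Big\}+\Big\{\frac{kw_{i+2}}{w_i}\Big\},\qquad 1\le i\le4,\quad 0<k<w_i .$$
The spectrum of $W$ consists of $2,2$ and the numbers $\sum_j\{kw_j/D\}$, for $0<k<D$.
\end{proposition}
\begin{proof}
The lattice spanned by $v_0$ and the $v_j$ with $j\ne i$ has index $w_i$. We have
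$$-v_i=-\frac D{w_i}v_0+\sum_{j\ne i}\frac{w_j}{w_i}v_j .$$
By coprimality, $-v_i$ generates the quotient group, and each non-zero element of this group is represented by a box point of $\ell_i$. At the box point representing $-kv_i$, the value of $\ell_i$ is
$$\{-kD/w_i\}+\sum_{j\ne i}\{kw_j/w_i\}.$$
Since $D\equiv w_{i-1}$ modulo $w_i$, two of these terms add up to $1$. By Lemma \ref{box} the numbers displayed in the statement belong to the spectrum. They lie strictly between $1$ and $3$. By Lemma \ref{milnor}, five spectral numbers remain.

The form $dx=x^{v_0}\,dx/x$ has order $1$, and every other monomial form has larger order. By (N1), $\alpha_1=1$, with multiplicity one. By symmetry $\alpha_\mu=3$, also with multiplicity one.

By A'Campo's theorem \cite{AC}, the trace of the monodromy is $(-1)^n=1$. The function $e^{2\pi i\ell_j}$ is a character of the quotient group attached to $\ell_j$. It is non-trivial, because $0<\ell_j(e_1)<1$. So the box points of each facet contribute $-1$ to the trace. The five remaining eigenvalues therefore add up to $5$, and must all equal $1$. Hence the three unknown spectral numbers are integers, and so are equal to $2$.

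For $W$, the spectrum is the list of weights of a monomial basis of $\Omega_W$. This space is graded by $\Z^4/\langle v_1,\dots,v_4\rangle$, which is cyclic of order $D$ with generator $v_0$. The box points of the facet $q$ give $D-1$ independent forms of non-zero degree, with the stated weights. The form
$$x^{v_1+v_3}\,dx/x=x_1^{a_1-1}x_3^{a_3-1}\,dx$$
has degree zero and weight $2$. It is non-zero, since setting $x_2=x_4=0$ turns $J_W$ into $(x_1^{a_1},x_3^{a_3})$. One spectral number remains, and by symmetry it is $2$.
\end{proof}

\section{The variance of the examples}

For integers $b,b'$ coprime to $c$, let
$$S(b,b';c)=12\sum_{k=1}^{|c|-1}\saw{kb/|c|}\,\saw{kb'/|c|} .$$
Then $S(b,b;c)=|c|-3+2/|c|$. For pairwise coprime non-zero integers $a,b,c$, Rademacher's reciprocity law \cite{Ra} reads
\begin{multline*}
\sgn(a)S(b,c;a)+\sgn(b)S(c,a;b)+\sgn(c)S(a,b;c)\\
=\frac a{bc}+\frac b{ca}+\frac c{ab}-3\sgn(abc).
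\end{multline*}
The signed version follows from the usual one because $\saw{\ }$ is odd.

\begin{proof}[Proof of Theorem \ref{counter}]
Only the formula for the variance is left. Let $L$ be the list $(w_1,w_2,w_3,w_4,-D)$. Its members are pairwise coprime and add up to $-\kappa$. For $c\in L$ put
$$M(c)=\sum_{b,b'\in L\setminus c}S(b,b';c)=12\sum_{k=1}^{|c|-1}\Big(\sum_{b\in L\setminus c}\saw{kb/|c|}\Big)^2 .$$
When $c=w_i$, the terms $b=w_{i-1}$ and $b=-D$ in the inner sum cancel. So Proposition \ref{spectra} says that
$$12V(f)=24+\sum_iM(w_i),\qquad 12V(W)=M(-D).$$

We compute $\sum_c\sgn(c)M(c)$. The terms with $b=b'$ contribute
$$-4\kappa-36+8\sum_c1/c.$$
The other terms group into the ten triples in $L$, each counted twice. Four triples have positive product and six have negative product. By reciprocity they contribute
$$12+2\sum_{\{b,c\}}\frac{-\kappa-b-c}{bc}=12-2\kappa e-8\sum_c\frac1c,\qquad\text{where } e=\sum_{\{b,c\}\subset L}\frac1{bc}.$$
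Adding these, we find
$$12V(f)=12V(W)-4\kappa-2\kappa e .$$

The polynomial $W$ is weighted homogeneous, with smallest spectral number $1-\kappa/D$. By the theorem of Hertling and Dimca,
$$12V(W)=(D+1)(2+2\kappa/D).$$
Since $\mu=D+1-\kappa$, it follows that
$$12V(f)=2\mu+2\kappa\,(1/D-e).$$

Finally, \eqref{circuit} gives $\prod(D/w_i-1)=\prod a_i=D+1$. Expanding the product, this says
$$\frac{D^3\kappa}{w_1w_2w_3w_4}+D^2e=D .$$
Hence $12V(f)=2\mu+2D\kappa^2/w_1w_2w_3w_4$, as required.
\end{proof}

\begin{remark}
The example $w=(38,35,27,29)$ can be checked without using $W$. The four sums $S(w_{i+1},w_{i+2};w_i)$ are $\frac6{19}$, $-\frac67$, $\frac2{27}$ and $\frac{36}{29}$. So the spectrum of $f$ gives
\begin{align*}
12V(f)&=24+2\sum_i\Big(w_i-3+\frac2{w_i}\Big)+2\Big(\frac6{19}-\frac67+\frac2{27}+\frac{36}{29}\Big)\\
&=260+\frac{4004}{74385}.
\end{align*}
Hertling's inequality would require $12V(f)\le260$.
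\end{remark}

\end{document}
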